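\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theox}{Theorem}
\renewcommand{\thetheox}{\Alph{theox}}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{claim}[theo]{Claim}
\newtheorem{question}[theo]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{subsection}

\title{Non-displaceable Lagrangian tori\\ with displaceable product}
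\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A product of Lagrangian submanifolds is usually shown to be non-displaceable by the K\"unneth formula, which requires the factors to have non-zero Floer homology over a common field. We show that this requirement cannot be dropped. We construct two closed toric manifolds, each with a stably non-displaceable torus fiber, such that the product of the two fibers is displaceable. One torus is rigid in characteristic $2$ and the other in characteristic $3$. More generally, the non-displaceable products in a finite collection of toric fibers can form any prescribed simplicial complex. The displacing isotopy comes from an equivariant map of degree zero and the $s$-cobordism theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

A compact subset $K$ of a symplectic manifold $M$ is \textit{displaceable} if $\phi(K)\cap K=\emptyset$ for some Hamiltonian diffeomorphism $\phi$. It is \textit{stably displaceable} if $K\times S^1$ is displaceable in $M\times T^*S^1$. For a Lagrangian submanifold, the main obstruction to both properties is Floer homology, and this obstruction may be present only in certain characteristics. A well-known instance is the Chiang Lagrangian, which Evans--Lekili \cite{EL15} proved to be non-displaceable by working in characteristic $5$.

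Kawamoto--Shelukhin \cite{KS23} turned this dependence into a tool by playing two characteristics against each other. They took two disjoint Lagrangians in $\C P^n$, rigid over $\F_2$ and over $\C$ respectively, and compared the two theories through Floer homology over $\Z$. This showed that the integral spectral norm is unbounded for $n>1$. In this paper we again bring together Lagrangians that are rigid in different characteristics, but we take their product. The outcome is a flexibility result.

\subsection{The product question}\label{sec:product}

Many non-displaceable sets are obtained as products. If two Lagrangians have non-zero Floer homology over the same field, then so does their product. Entov--Polterovich \cite{EP09} proved the analogous statement for heavy sets, again over a fixed field, and Abreu--Macarini \cite{AM13} combined products with symplectic reduction to find non-displaceable toric fibers. These results leave open whether rigidity itself passes to products.

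\begin{question}\label{q:product}
Let $K_1\subset M_1$ and $K_2\subset M_2$ be stably non-displaceable compact sets. Is $K_1\times K_2$ non-displaceable in $M_1\times M_2$? Is this true at least for Lagrangians with non-zero Floer homology, or for toric fibers?
\end{question}

Stability is the natural hypothesis here. Polterovich observed that two parallel circles in $S^2$ can form a set that is non-displaceable for area reasons, but becomes displaceable after multiplication by a circle; see \cite{Kaw16,MS21}. In that example the first factor is already stably displaceable. We regard Question \ref{q:product} as folklore, and to our knowledge it was open in each of its three forms. Its quantitative relative, the product property of capacities, is raised in \cite{CHLS07}. For recent work on products and on coefficients in that setting, see \cite{LZ26} and \cite{Deu26}.

Our main result answers all three forms in the negative.

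\begin{theox}\label{thm:main}
There are closed toric symplectic manifolds $M_1,M_2$ and Lagrangian torus fibers $L_1\subset M_1$, $L_2\subset M_2$ with the following properties.
\begin{enumerate}
\item The tori $L_1$ and $L_2$ have non-zero Floer homology in characteristic $2$ and $3$, respectively. Every Cartesian power of either one is stably non-displaceable.
\item The torus $L_1\times L_2$ is displaceable in $M_1\times M_2$.
\end{enumerate}
\end{theox}

\begin{remark}
It follows that no obstruction to displacement which is preserved by products can detect all stably non-displaceable Lagrangians, even among toric fibers. The situation resembles Pontryagin's example \cite{Pon30} of two compacta of dimension two, attached to different primes, whose product has dimension three.
\end{remark}

\subsection{Tori with torsion Floer homology}\label{sec:tori}

The examples are easy to describe. For integers $N>k\geq 2$, let $\Z/k$ act on $\C^N$ by scalar multiplication by roots of unity. Consider the quotient of a spherical shell
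\begin{equation}\label{eq:shell}
\{Z\in\C^N : N/2\leq \pi|Z|^2\leq 3N/2\}\big/(\Z/k).
\end{equation}
Collapsing the Hopf circles on its two boundary components, we obtain a closed toric symplectic manifold $M(k,N)$. As a complex manifold it is the bundle $\mathbb{P}(\mathcal O\oplus\mathcal O(k))$ over $\C P^{N-1}$. It contains the toric fiber
\[
L(k,N):=\{\pi|Z_1|^2=\dots=\pi|Z_N|^2=1\}\big/(\Z/k).
\]
We also write $S^2_A$ for the sphere of area $A$, and $E\subset S^2_A$ for its equator.

\begin{theox}\label{thm:gcd}
Fix integers $k_1,\dots,k_r\geq2$ and consider the torus
\begin{equation}\label{eq:torus}
\prod_{i=1}^r L(k_i,N)\times E^d\ \subset\ \prod_{i=1}^r M(k_i,N)\times (S^2_A)^d .
\end{equation}
\begin{enumerate}
\item If a prime $p$ divides every $k_i$, then for all $N>\max k_i$, $d\geq 0$ and $A>0$, this torus has non-zero Floer homology in characteristic $p$ and is stably non-displaceable.
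\item If $\gcd(k_1,\dots,k_r)=1$, then for every sufficiently large $N$ there is $A_0$ such that this torus is displaceable whenever $A\geq A_0$ and $d\geq 4r(N-2)+1$.
\end{enumerate}
\end{theox}

The first part is a short computation with the disc count of Cho--Oh \cite{CO06}. The same computation shows that, over the integers, the unit in the Floer homology of $L(k,N)$ is killed by $k$. The Floer homology of the product therefore vanishes when the $k_i$ have no common factor. The main work of the paper is to turn this vanishing into an isotopy.

Here is an outline. Put $G=\prod\Z/k_i$. We must displace a product of circles in $(\C^N)^r$ by a $G$-equivariant isotopy. A long translation displaces it, but is not equivariant. We therefore let the translation vector depend on an auxiliary variable $w$ in a representation of $G$, which deals with everything except a neighborhood of $w=0$. When the $k_i$ have no common factor, the locus $w=0$ can be enclosed in an invariant $h$-cobordism, and the $s$-cobordism theorem removes the intersections there. Finally, $G$ is not allowed to act on the auxiliary factors, so we obtain $w$ by twisting ordinary variables with many angle coordinates of the torus. Each of the conjugate action coordinates then moves only slightly. This is why $N$ has to be large.

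\begin{remark}
The topological input is the equivariant map of degree zero which Conner--Floyd \cite{CF59} used, through its mapping telescope, to construct periodic maps without fixed points. Auxiliary variables are borrowed from the theory of generating functions. For the role of stable Morse theory and Whitehead torsion in Lagrangian intersections, see Eliashberg--Gromov \cite{EG98}.
\end{remark}

\subsection{Application: prescribing the rigid products}\label{sec:patterns}

Given non-displaceable Lagrangians $L_1,\dots,L_n$, the sets $I\subset\{1,\dots,n\}$ for which $\prod_{i\in I}L_i$ is non-displaceable form a simplicial complex. By using one prime for each maximal face, we see that there is no further restriction.

\begin{theox}\label{thm:patterns}
Let $\Sigma$ be a simplicial complex with vertex set $\{1,\dots,n\}$. There are Lagrangian fibers $L_1,\dots,L_n$ of closed toric manifolds such that, for non-empty $I\subset\{1,\dots,n\}$, the product $\prod_{i\in I}L_i$ is stably non-displaceable if $I\in\Sigma$, and displaceable if $I\notin\Sigma$.
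\end{theox}

For example, there are $n$ tori whose product is displaceable although the product of any $n-1$ of them is not.

\section{Preliminaries}

\subsection{Conventions and notation}

\begin{itemize}
\item We write $S^1=\R/\Z$. A manifold is identified with the zero section of its cotangent bundle. Hamiltonian diffeomorphisms of open manifolds are generated by compactly supported Hamiltonians.
\item In cotangent coordinates $(b,\eta)$, Hamilton's equations are $\dot b=\partial_\eta H$, $\dot\eta=-\partial_bH$.
\item Action-angle coordinates identify $\C\setminus\{0\}$ with $\{I>-1\}\subset T^*S^1$. The angle of $Z$ is the phase $Z/|Z|$, and its action is $I=\pi|Z|^2-1$.
\item On a Hermitian vector space, $\langle\tau,z\rangle$ denotes the symplectic pairing, with the sign for which the Hamiltonian $z\mapsto\langle\tau,z\rangle$ generates the translations $z\mapsto z+s\tau$. It is invariant under unitary maps.
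\item For a field $\K$, the Novikov field is $\Lambda_\K=\{\sum_j a_jT^{\lambda_j}: a_j\in\K,\ \lambda_j\in\R,\ \lambda_j\to+\infty\}$.
\end{itemize}

\subsection{Floer homology of toric fibers}

We use the pearl model of Lagrangian Floer homology. Let $L$ be a monotone Lagrangian torus in a closed symplectic manifold $M$, with its standard spin structure. Let $\Lambda$ be a field and $\rho\colon H_2(M,L;\Z)\to\Lambda^\times$ a homomorphism. Counting pearl trajectories in the class $\beta$ with weight $\rho(\beta)$ defines a $\Z/2$-graded complex, whose homology we denote by $QH(L;\rho)$. See \cite{BC09} for the construction, and \cite{BC12,Zap15} for orientations and general coefficients.

\begin{theo}[\cite{BC09,BC12}]\label{thm:wide}
For a class $\beta$ of Maslov index $2$, let $\nu(\beta)\in\Z$ be the signed count of holomorphic discs in the class $\beta$ whose boundary passes through a generic point of $L$. If
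\[
\sum_\beta\nu(\beta)\rho(\beta)\,\partial\beta=0\quad\text{in }H_1(L;\Lambda),
\]
then $QH(L;\rho)\cong H_*(L;\Lambda)$.
\end{theo}

The characteristic plays no role in this statement. The hypothesis says that the differential vanishes on the classes of codimension one, and the Leibniz rule then makes it vanish on all classes.

Now let $(M,\omega)$ be a closed toric manifold with its standard complex structure $J_0$, and let $L$ be the fiber over an interior point of the moment polytope. Let $v_j\in H_1(L;\Z)$ be the primitive inward normals of the facets, and let $\ell_j>0$ be the affine distances from the point to the facets.

\begin{theo}[\cite{CO06}]\label{thm:discs}
The $J_0$-holomorphic discs of Maslov index $2$ on $L$ are regular. They represent classes $\beta_j$, one for each facet, with $\partial\beta_j=v_j$ and $\omega(\beta_j)=\ell_j$. Exactly one disc in each class passes through each point of $L$, and all these discs count with the same sign.
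\end{theo}

The next statement is the criterion of Cho--Oh, read over an arbitrary field. Floer theory over $\Z$ for a class of manifolds containing all Fano manifolds is developed in \cite{FOOO13}. Since the criterion is usually stated in characteristic zero and our fibers are not monotone, we explain how it follows from the monotone theory.

\begin{prop}\label{prop:criterion}
Suppose that $(M,J_0)$ is Fano and that, for some field $\K$,
\begin{equation}\label{eq:balanced}
\sum_jT^{\ell_j}v_j=0\quad\text{in }H_1(L;\Lambda_\K).
\end{equation}
Then the Floer homology of $L$ over $\Lambda_\K$ is non-zero, and $L$ is non-displaceable in $(M,\omega)$.
\end{prop}

\begin{proof}
As $M$ is Fano, it has a torus-invariant K\"ahler form with a monotone fiber. The complexified torus acts transitively on the set of fibers in the open orbit. Pulling the form back by one of its elements, we get a $J_0$-K\"ahler form $\omega'$ for which $L$ is monotone. We use only $\omega'$-compatible almost complex structures $J$ close enough to $J_0$ to tame $\omega$ as well. For each of them,
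\begin{equation}\label{eq:positive}
\text{non-constant discs on $L$ have Maslov index $\geq2$, and spheres have $c_1\geq1$.}
\end{equation}
The pearl complex of $L\subset(M,\omega)$ over $\Lambda_\K$ is then the pearl complex $(\mathcal C,\partial)$ of the monotone torus $L\subset(M,\omega')$ with the weights $\rho(\beta)=T^{\omega(\beta)}$. Its homology is non-zero by Theorems \ref{thm:wide} and \ref{thm:discs}.

Suppose that a Hamiltonian $H$ displaces $L$ in $(M,\omega)$, and let $X_H$ be its vector field with respect to $\omega$. Consider the usual chain homotopy between the identity of $\mathcal C$ and the composition of the two PSS maps \cite{BC09,Zap15}; compare also \cite{Oh97}. It counts pearl trajectories in which one disc is replaced by a strip $u$ with boundary on $L$ solving
\[
\partial_su+J\big(\partial_tu-\alpha_R(s)X_H\big)=0,\qquad R\geq0.
\]
Here $\alpha_R$ are bump functions with $\alpha_0=0$ and with $\alpha_R=1$ on $[-R,R]$ for $R\geq1$.

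Monotonicity has two uses in this construction. The first is that removing a bubble, or passing to underlying simple discs, lowers the index by at least two. This holds here by \eqref{eq:positive}, so transversality and the description of the boundaries of the one-dimensional moduli spaces are unchanged. The second is to bound the energy. Here the $\omega$-energy of a trajectory in the class $\beta$ is at most $\omega(\beta)+\|H\|$, where $\|H\|$ is the Hofer norm. As $H$ has no chords from $L$ to $L$, a bound on the energy also bounds $R$. Gromov compactness therefore applies below each level of $\omega$-area, and the count with weights $T^{\omega(\beta)}$ converges in $\Lambda_\K$.

We obtain a map $h\colon\mathcal C\to\mathcal C$ with $\partial h+h\partial=\mathrm{id}$, since the PSS maps factor through the zero complex. This contradicts $H_*(\mathcal C)\neq0$.
\end{proof}

\subsection{The $s$-cobordism theorem}

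The Whitehead group of a finitely generated free abelian group vanishes \cite{BHS64}. The theorem of Barden, Mazur and Stallings thus takes the following form.

\begin{theo}[\cite{Ker65,BHS64}]\label{thm:scob}
A compact connected smooth $h$-cobordism of dimension at least $6$ with free abelian fundamental group is diffeomorphic to the product of one of its ends with an interval.
\end{theo}

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:gcd}: rigidity}

The torus acting effectively on $M(k,N)$ is $T^N/(\Z/k)$, whose lattice is
\[
\Z^N+\Z v,\qquad v=\tfrac1k(e_1+\dots+e_N).
\]
In the coordinates $x_j=\pi|Z_j|^2$, the moment polytope is given by
\[
x_j\geq0\quad(1\leq j\leq N),\qquad \frac{N}{2k}\pm\frac{x_1+\dots+x_N-N}{k}\geq0 .
\]
Its inward normals are $e_1,\dots,e_N,v,-v$. The normals at a vertex are $N-1$ of the $e_j$ and one of $\pm v$. They form a basis of the lattice, so the polytope is Delzant. Since $k<N$, the polytope $\{x_j\geq0,\ |\sum x_j-N|\leq k\}$ has the same normal fan, and all its facets are at affine distance one from $(1,\dots,1)$. Hence $M(k,N)$ is Fano.

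\begin{proof}[Proof of Theorem \ref{thm:gcd}, part 1]
The torus $L(k,N)$ lies over $(1,\dots,1)$, so its sum \eqref{eq:balanced} equals
\[
T(e_1+\dots+e_N)+T^{N/2k}(v-v)=kTv .
\]
This vanishes over $\F_p$ when $p$ divides $k$. For an equator the sum vanishes over every field. The sum for a product of fibers is the direct sum of those of the factors, and a product of Fano manifolds is Fano. Proposition \ref{prop:criterion} with $\K=\F_p$ therefore applies to \eqref{eq:torus}.

It also applies after multiplying by one more equator in a sphere $S^2_{A'}$ of any area. Every compact subset of $T^*S^1$ lies in an annulus $\{|\eta|<A'/2\}$, which is $S^2_{A'}$ with the poles removed. This gives stable non-displaceability.
\end{proof}

\subsection{A homotopy circle without fixed points}

In this section and the next we assume that $\gcd(k_1,\dots,k_r)=1$, so in particular $r\geq2$. Let $\T=U(1)^r$ act coordinatewise on $V=\C^r$, and let
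\[
G=\Z/k_1\times\dots\times\Z/k_r\subset\T .
\]
Both groups act on the unit sphere $S\subset V$ and on $W=V\oplus V$. They act on $W\times S^1$ through the first factor. We begin with the construction of Conner--Floyd \cite{CF59}, in the generality we need.

\begin{lemma}\label{lem:CF}
There is a smooth $G$-equivariant map $\varphi\colon S\to S$ of degree zero.
\end{lemma}

\begin{proof}
Let $n_i$ be the largest divisor of $|G|$ prime to $k_i$, and choose integers $d_i$ with $d_i\equiv1 \pmod{k_i}$ and $d_i\equiv 0\pmod{n_i}$. Every prime fails to divide some $k_i$, so $|G|$ divides $d_1\cdots d_r$. The continuous map
\[
(\rho_1e^{\sqrt{-1}\alpha_1},\dots,\rho_re^{\sqrt{-1}\alpha_r})\longmapsto(\rho_1e^{\sqrt{-1}d_1\alpha_1},\dots,\rho_re^{\sqrt{-1}d_r\alpha_r})
\]
is $G$-equivariant and has degree $d_1\cdots d_r$.

The group $G$ preserves orientation and acts freely where all coordinates are non-zero. Choose a small closed ball there whose translates are pairwise disjoint. By changing the map inside the ball, we can add any integer $a$ to its degree. Repeating the change equivariantly on the translates adds $a|G|$ in total, so we can reach degree zero. To make the map smooth, approximate it by a smooth map to $V$, average over $G$, and project radially to $S$.
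\end{proof}

\begin{prop}\label{prop:Y}
There is a compact $G$-invariant submanifold with boundary $Y\subset W\times S^1$, of codimension zero, such that
\begin{itemize}
\item $0<|w|<2$ for all $(w,t)\in Y$;
\item the inclusion $Y\to W\times S^1$ is a homotopy equivalence.
\end{itemize}
\end{prop}

\begin{proof}
We thicken the mapping torus of $\varphi$. Let $S_0=\{(v,0,0):v\in S\}\subset V\times V\times S^1$. Choose a smooth function $b\colon[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$, and put
\[
c(v,t)=\big((1-b(t))v+b(t)\varphi(v),\ \sin(\pi t)\,v,\ t\big),\qquad (v,t)\in S\times[0,1].
\]
This map is equivariant, and its $W$-component has norm in $(0,\sqrt2]$. It embeds $S\times(0,1)$ in the complement of $S_0$. It maps the two ends to $S_0$ by the identity and by $\varphi$.

For $t$ near $0$ or $1$, the distance from $c(v,t)$ to $S_0$ is $(\sin^2(\pi t)+\min(t,1-t)^2)^{1/2}$. Hence the cylinder is transverse to the boundary of a thin closed metric tube $U$ around $S_0$, and its part outside $\Int U$ is $c(S\times[t_0,1-t_0])$ for some $t_0>0$. Let $Y$ be the union of $U$ and a thin invariant tubular neighborhood of this part, with the corners rounded invariantly. The first property holds.

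Retracting the two tubes onto their cores shows that $Y$ is homotopy equivalent to the mapping torus of $\varphi$, with $t$ corresponding to the projection to $S^1$. By Hopf's theorem $\varphi$ is null-homotopic. The infinite cyclic cover of the mapping torus is then a telescope of null-homotopic maps, hence contractible. Thus $t\colon Y\to S^1$ is a homotopy equivalence.
\end{proof}

\begin{remark}
This is the only step that uses the arithmetic hypothesis, and it fails without it. If $p$ divided every $k_i$, the diagonal subgroup $\Z/p\subset G$ would act freely on the universal cover of $Y$, a contractible manifold. This is impossible.
\end{remark}

We fix $Y$, together with a smooth $G$-invariant function $g\colon W\times S^1\to[0,\infty)$ such that $Y=\{g\leq1\}$ and $1$ is a regular value. We also fix $\delta>0$ such that $[1-2\delta,1]$ consists of regular values of $g$. None of these choices involves $N$.

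\subsection{Proof of Theorem \ref{thm:gcd}: displacement}

Write $M=\prod_iM(k_i,N)$ and $L=\prod_iL(k_i,N)$. The main step is to show that multiplication by $L\times S^1$ allows one to remove a transverse intersection point of two Lagrangians.

\begin{prop}\label{prop:local}
Let $N$ be sufficiently large and $D=4r(N-2)$. There is a compactly supported Hamiltonian diffeomorphism $\Psi$ of $M\times T^*S^1\times\C^D$ such that
\[
\Psi(L\times S^1\times \sqrt{-1}\,\R^D)\cap(L\times S^1\times\R^D)=\emptyset .
\]
\end{prop}

We first set up coordinates. Let $m=N-2\geq2$ and write
\[
(\C^N)^r=V^N=W\times V^m .
\]
We denote the first component by $z\in W$. On $V^m$ we use action-angle coordinates, with angles $\theta=(\theta_1,\dots,\theta_m)\in\T^m$ and actions $I_{ij}$, where $1\leq i\leq r$ and $1\leq j\leq m$.

Let $\Omega\subset(\C^N)^r$ be the open set on which all coordinates of $V^m$ are non-zero and each of the $r$ vectors $Z^{(i)}\in\C^N$ satisfies $N/2<\pi|Z^{(i)}|^2<3N/2$. It is also an open subset of $W\times T^*\T^m$. The group $G$ acts freely on $\Omega$, and by \eqref{eq:shell} the quotient $\Omega/G$ is an open subset of $M$. The preimage of $L$ is
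\[
\wt L=T_W\times\T^m,
\]
where $T_W\subset W$ is the product of the circles of area one.

The space of auxiliary variables is $Q=W^m\times S^1=\R^D\times S^1$, with points $(\xi,t)$, $\xi=(\xi_1,\dots,\xi_m)$. We stress that $G$ acts \textit{trivially} on $Q$. Put $B=\wt L\times Q$, so that $B/G=L\times Q$. Define
\begin{equation}\label{eq:w}
w=w(\theta,\xi)=\frac1{\sqrt m}\sum_{j=1}^m\theta_j\cdot\xi_j\ \in W .
\end{equation}
Then $w(\gamma\theta,\xi)=\gamma\, w(\theta,\xi)$ for $\gamma\in G$. For fixed $\theta$, let $\xi^\perp$ be the orthogonal projection of $\xi$ to the kernel of $w(\theta,\cdot)$. The map $\xi\mapsto(w,\xi^\perp)$ is a linear isometry onto the sum of $W$ and this kernel, so $|\xi|^2=|w|^2+|\xi^\perp|^2$. Consider the $G$-invariant function
\begin{equation}\label{eq:F}
F(\theta,\xi,t)=g(w,t)+|\xi^\perp|^2=g(w,t)+|\xi|^2-|w|^2 ,
\end{equation}
and let $\cY=\{F\leq1\}\subset B$. On $\cY$ we have
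\begin{equation}\label{eq:bounds}
(w,t)\in Y,\qquad |\xi|^2\leq5 .
\end{equation}
The derivative of $F$ along $Q$ satisfies $|d_QF|^2=|dg|^2+4|\xi^\perp|^2$. The set of $(w,t,s)\in W\times S^1\times\R$ with $1-2\delta\leq g(w,t)+s^2\leq1$ is compact, and $|dg|^2+4s^2$ is positive on it by the choice of $\delta$. Hence there is a constant $c_0>0$, independent of $m$, such that
\begin{equation}\label{eq:gradient}
|d_QF|\geq c_0\quad\text{on }\{1-2\delta\leq F\leq1\}.
\end{equation}

\begin{claim}\label{claim:f}
There is a smooth $G$-invariant function $f\colon B\to\R$ which equals $F$ near $\cY$, equals $|\xi|^2$ for $|\xi|\geq3$, and has no critical points outside $\Int\cY$.
\end{claim}

\begin{proof}
Let $B_3=\{|\xi|\leq3\}\subset B$ and $\cX=B_3\setminus\Int\cY$. By \eqref{eq:bounds} and \eqref{eq:gradient}, $\cX$ is a smooth compact cobordism from $\partial\cY$ to $\partial B_3$. We show that it is an $h$-cobordism.

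Scaling $\xi^\perp$ to zero retracts the pair $(B,\cY)$ onto $(\wt L\times W\times S^1,\wt L\times Y)$. By Proposition \ref{prop:Y}, the inclusion $\cY\to B$ is a homotopy equivalence, and hence so is $\cY\to B_3$.

The vector $\xi^\perp$ ranges over a space of dimension $e=4r(m-1)\geq3$. The locus $\xi^\perp=0$ has codimension $e$ in $\partial\cY$, and its complement is an $S^{e-1}$-bundle over $\wt L\times\Int Y$. So $\partial\cY$ is connected and $\pi_1(\partial\cY)\to\pi_1(\cY)$ is an isomorphism. Consequently $\cX$ is connected, and van Kampen's theorem shows that $\pi_1(\cX)\to\pi_1(B_3)$ is an isomorphism. The inclusions of $\partial\cY$ and of $\partial B_3=\wt L\times S^{D-1}\times S^1$ in $B_3$ are isomorphisms on $\pi_1$, so the same holds for their inclusions in $\cX$.

With coefficients in $\Z[\pi_1(B_3)]$, excision gives $H_*(\cX,\partial\cY)=H_*(B_3,\cY)=0$. Thus $\partial\cY\to\cX$ is a homotopy equivalence. By Poincar\'e--Lefschetz duality with the same coefficients, so is $\partial B_3\to\cX$.

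Since $G$ acts freely, $\cX/G$ is an $h$-cobordism as well. Its fundamental group is $\pi_1(L\times Q)$, which is free abelian. By Theorem \ref{thm:scob}, $\cX/G$ carries a function without critical points, equal to $1$ on the inner boundary and to $9$ on the outer one. By the uniqueness of collars, we may take it to agree with $F$ and with $|\xi|^2$ near these boundaries. Lift it to $\cX$, and extend it by $F$ and by $|\xi|^2$.
\end{proof}

Next we define the Hamiltonian that performs the translations. Fix smooth functions $\chi\colon\R\to[0,1]$ and $\kappa\colon\R\to\R$ with
\[
\chi=1\text{ on }(-\infty,1-2\delta],\quad \chi=0\text{ on }[1-\delta,\infty),\quad
\kappa'>0\text{ on }(-\infty,1),\quad\kappa=0\text{ on }[1,\infty).
\]
Fix $R$ with $R\min_Y|w|>\diam T_W$. For a constant $C>0$ to be chosen, put
\begin{equation}\label{eq:H}
\tau=R\,\chi(F)\,w,\qquad H=\langle\tau,z\rangle+C\kappa(F).
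\end{equation}
This is a $G$-invariant Hamiltonian on $W\times T^*(\T^m\times Q)$. It vanishes, together with its differential, where $F\geq1$.

Let $\phi^s$ be its flow. Since $H$ does not depend on the momenta, the flow preserves $(\theta,\xi,t)$, and hence $F$ and $\tau$. It moves $z$ to $z+s\tau$. Integrating the equation for the momenta, we find that $\phi^1$ sends the point $(z,\theta,\xi,t)\in B$ to the point over $(\theta,\xi,t)$ with
\begin{equation}\label{eq:flow}
W\text{-component }\ z+\tau,\qquad\text{momentum }\ -C\kappa'(F)\,dF-\langle d\tau,\,z+\tau/2\rangle .
\end{equation}
As a function of $(w,t,|\xi^\perp|^2)$, the vector $\tau$ is compactly supported and does not depend on $m$. So there is $C_1$, independent of $m$ and $C$, with $|\langle d_Q\tau,z+\tau/2\rangle|\leq C_1$ for all $z\in T_W$. We now fix $C$, independently of $m$, so that
\begin{equation}\label{eq:C}
C\,c_0\min_{[1-2\delta,\,1-\delta]}\kappa'>C_1 .
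\end{equation}

\begin{claim}\label{claim:room}
If $m$ is sufficiently large, then $\phi^s(B)\subset\Omega\times T^*Q$ for all $s\in[0,1]$.
\end{claim}

\begin{proof}
Only the points of $\cY$ move. By \eqref{eq:F} and \eqref{eq:H}, we can write $H=h(z,w,t,|\xi|^2)$ for a smooth function $h$ on $W\times W\times S^1\times\R$ that does not depend on $m$. Along trajectories starting in $\cY$, we have $|w|\leq2$, $|\xi|\leq3$ and $|z|\leq\max_{T_W}|z|+2R$. Hence $|\partial_wh|\leq C_2$ along them, with $C_2$ independent of $m$.

The angles enter $H$ only through $w$. By \eqref{eq:w}, the derivative of $w$ with respect to the angle conjugate to $I_{ij}$ has norm at most $2\pi|\xi_j|/\sqrt m$. The actions start at zero, so $|I_{ij}|\leq2\pi C_2|\xi_j|/\sqrt m$ for $s\in[0,1]$. Using the Cauchy--Schwarz inequality for the sum, we get
\[
|I_{ij}|\leq\frac{6\pi C_2}{\sqrt m},\qquad\sum_{j=1}^m|I_{ij}|\leq6\pi C_2 .
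\]
For large $m$, the first bound gives $I_{ij}>-1$. Writing $z^{(i)}\in\C^2$ for the first two coordinates of $Z^{(i)}$, we have
\[
\pi|Z^{(i)}|^2-N=\pi|z^{(i)}|^2-2+\sum_{j=1}^mI_{ij}.
\]
This is bounded independently of $m$, so its absolute value is less than $N/2$ for large $m$.
\end{proof}

Fix such an $m$, and then a function $f$ as in Claim \ref{claim:f}. Using action-angle coordinates on $W$ as well, we identify a neighborhood of $\wt L$ in $\Omega$ with a neighborhood of the zero section in $T^*\wt L$. The derivative of $f$ along $\wt L$ has compact support. For small $\eps>0$, the graph $\Gamma$ of $\eps\,df$ is therefore a Lagrangian submanifold of $\Omega\times T^*Q$.

\begin{claim}\label{claim:disjoint}
We have $\phi^1(B)\cap\Gamma=\emptyset$.
\end{claim}

\begin{proof}
Suppose that the image \eqref{eq:flow} of a point $(z,\theta,\xi,t)\in B$ lies on $\Gamma$. Where $F\leq1$ we have $df=dF$, and $F$ does not depend on $z$. The points of $\Gamma$ in this region thus have $W$-component in $T_W$ and momentum $\eps\,dF$. We consider three cases according to the value of $F(\theta,\xi,t)$.

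If $F\leq1-2\delta$, then $|\tau|=R|w|>\diam T_W$ by \eqref{eq:bounds}. Hence $z+\tau\notin T_W$, a contradiction.

If $1-2\delta\leq F\leq1-\delta$, comparing the momenta along $Q$ gives
\[
(C\kappa'(F)+\eps)\,d_QF=-\langle d_Q\tau,\,z+\tau/2\rangle .
\]
The right-hand side has norm at most $C_1$. The left-hand side has larger norm, by \eqref{eq:gradient} and \eqref{eq:C}.

If $F\geq1-\delta$, then $\tau$ and $d\tau$ vanish. In this region $\phi^1(B)$ is the graph of $-C\kappa'(F)\,dF$ in $T^*B$, so
\[
\eps\,df+C\kappa'(F)\,dF=0 .
\]
For $F\leq1$, the left-hand side is a positive multiple of $dF$, which is non-zero by \eqref{eq:gradient}. For $F\geq1$, it equals $\eps\,df$, which is non-zero by Claim \ref{claim:f}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\Pi\subset T^*\R^D$ be the graph of $\eps\,d|\xi|^2$. It is a linear Lagrangian subspace transverse to the zero section. The Hamiltonian $-\eps(f-|\xi|^2)$ moves $\wt L\times S^1\times\Pi$ to $\Gamma$ through graphs, and these stay in $\Omega\times T^*Q$ when $\eps$ is small. By Claim \ref{claim:room}, the isotopy $\phi^s(B)$ stays in the same set.

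Both Hamiltonians are $G$-invariant, so they descend to the open subset $(\Omega/G)\times T^*Q$ of $M\times T^*Q$. Both vanish for $|\xi|\geq3$, so each moves only a compact part of the Lagrangian concerned. Cutting them off outside neighborhoods of the traces of these parts, we obtain compactly supported Hamiltonian diffeomorphisms $\phi,\psi$ of $M\times T^*S^1\times T^*\R^D$. By Claim \ref{claim:disjoint},
\[
\phi(L\times S^1\times\R^D)\cap\psi(L\times S^1\times\Pi)=\emptyset .
\]
Choose a linear symplectic identification $T^*\R^D\cong\C^D$ taking the zero section to $\R^D$ and $\Pi$ to $\sqrt{-1}\,\R^D$. Then $\Psi=\phi^{-1}\psi$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gcd}, part 2]
Take $N$, $D$ and $\Psi$ as in Proposition \ref{prop:local}. It is enough to treat $d=D+1$.

Let $E'\subset S^2_A$ be a great circle orthogonal to $E$. The two circles meet in two antipodal points. The open hemisphere centered at either point is symplectomorphic to the disc of area $A/2$ in $\C$, by a map taking $E$ and $E'$ to the real and imaginary axes. Taking products, we get $2^D$ disjoint polydiscs in $(S^2_A)^D$. They cover $E^D\cap(E')^D$, and in each of them the two tori are given by $\R^D$ and $\sqrt{-1}\,\R^D$. We identify the remaining sphere, minus its poles, with $\{|\eta|<A/2\}\subset T^*S^1$.

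For all large $A$, the support of the Hamiltonian generating $\Psi$ fits in the product of $M$, this annulus and one polydisc. Applying $\Psi$ in all $2^D$ polydiscs, we obtain a Hamiltonian diffeomorphism of $M\times(S^2_A)^{D+1}$ that moves $L\times E\times(E')^D$ off $L\times E^{D+1}$. Since $E'$ is the image of $E$ under a rotation, $L\times E^{D+1}$ is displaceable.
\end{proof}

\subsection{Proofs for Sections \ref{sec:product} and \ref{sec:patterns}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $N$, $A$ and $d$ as in part 2 of Theorem \ref{thm:gcd} for $(k_1,k_2)=(2,3)$, and put
\[
L_1=L(2,N)\subset M(2,N),\qquad L_2=L(3,N)\times E^d\subset M(3,N)\times(S^2_A)^d .
\]
Then $L_1\times L_2$ is displaceable. Part 1 applies to every power of $L_1$ with $p=2$, and to every power of $L_2$ with $p=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:patterns}]
Assign distinct primes $p_\sigma$ to the maximal faces $\sigma$ of $\Sigma$, and let $k_i=\prod_{\sigma\ni i}p_\sigma$. The numbers $k_i$ with $i\in I$ have a common prime factor exactly when $I$ lies in a maximal face, that is, when $I\in\Sigma$. Choose $N$, and then $A$, so large that part 2 of Theorem \ref{thm:gcd} applies to each of the finitely many $I\notin\Sigma$. Let $d=4n(N-2)+1$ and $L_i=L(k_i,N)\times E^d$. The two parts of Theorem \ref{thm:gcd} give the two assertions.
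\end{proof}

\section{Discussions}

\subsection{Monotone Lagrangians}

The tori in Theorem \ref{thm:main} are not monotone. This is unavoidable among toric fibers, since a monotone fiber has non-zero Floer homology over $\C$ for some local system. Our construction does not decide Question \ref{q:product} for monotone Lagrangians in closed manifolds. The pair used in \cite{KS23} is a natural test case.

\begin{question}
Is the product of $\R P^2$ and the Chekanov torus displaceable in $\C P^2\times\C P^2$?
\end{question}

\subsection{Dimension and stabilization}

The value of $N$ depends on derivative bounds for the function $g$. We have not estimated it, and the dimensions of our examples are large. The proof also relies on the auxiliary spheres, which we absorbed into one of the factors.

\begin{question}
Is $L(2,N)\times L(3,N)$ itself displaceable for large $N$? Can Theorem \ref{thm:main} hold with $M_1$ and $M_2$ of dimension four?
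\end{question}

\subsection{Probes}

The usual way to displace a toric fiber is McDuff's method of probes \cite{McD11}. A probe in a product of polytopes enters through a facet of one factor, and it projects into a probe of that factor. If it displaces a product of fibers, its projection displaces the corresponding fiber. The torus $L_1\times L_2$ is therefore displaceable, but not by a probe. Earlier fibers with this property were found by Abreu--Borman--McDuff \cite{ABM14} using extended probes.

\end{document}
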